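# The age of shocks in kicked Burgers turbulence on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inviscid Burgers equation on the whole line is considered with smooth Gaussian kicks whose potential has a monotone covariance of finite range. It is proved that, in the steady state, the density of $T$-global shocks is $T^{-2/3+o(1)}$ and the probability that a shock has age $A$ is $A^{-5/3+o(1)}$. A fluid segment of length $\ell$ is absorbed in a time $\ell^{3/2+o(1)}$. These are the exponents predicted by Bec and Khanin. The proof uses neither a scaling hypothesis nor exact solvability. It rests on an identity that expresses velocity correlations through close encounters of minimizers.

**Key words:** Burgers turbulence, random kicks, shocks, KPZ scaling

## I. Introduction

The inviscid Burgers equation driven by random kicks,
$$\partial_tu+u\,\partial_xu=\sum_nF_n'(x)\,\delta(t+n),\qquad u=\partial_xh,\tag{1.1}$$
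is a model of turbulence in which all dissipation takes place in shocks. The potential $h$ is also the ground-state energy of a directed polymer and the height of an interface of Kardar–Parisi–Zhang (KPZ) type. Under periodic forcing, one main shock has existed forever [2]. For an unbounded domain, Bec and Khanin [1] replaced it by the $T$-global shocks, those older than $T$. They predicted a density $\rho(T)\propto T^{-2/3}$ for these shocks and a probability density function (PDF) $p(A)\propto A^{-5/3}$ for the age. Their evidence was numerical, together with a phenomenological argument that assumes square-root increments of $h$.

Stationary solutions on the line were later constructed for Poisson forcing [3] and for kicks [4]; the conjectural scaling picture is described in [5]. For shot-noise kicks, Bakhtin [6] recently proved that the density of shocks is finite, that no shock is eternal, and that minimizers converge exponentially. These statements give no decay rate for $\rho$.

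Analogous exponents are known in exactly solvable models. The exponent $2/3$ governs coalescence in exponential last-passage percolation [7,8]. In the directed landscape, the intensity of shock points for flat data [9] and the $t^{-5/3}$ tail of the coalescence-time density [10] have been found. Convergence to that landscape has also been announced for lattice models with more general weights [11]. None of these works treats (1.1), where the invariant measure is not explicit and minimizers never merge.

The goal of the present paper is to prove both predicted exponents for (1.1) with a smooth force of arbitrary strength. We know of no earlier proof of a power law for $\rho$ with such a force.

The paper is arranged as follows. Section II defines the model and states the theorem. Section III derives an exact relation for pairs of minimizers, a smooth-force counterpart of the integration-by-parts identities in [9,12,13]. Section IV shows that two minimizers have few close encounters. In Sec. V this is turned into a bound on the displacement of fluid particles. Shocks are counted in Sec. VI, and Sec. VII contains concluding remarks.

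## II. Kicked forcing and $T$-global shocks

The kick $F_n$ acts at time $-n$, and we call $n$ the *depth*. The kicks are independent, centered, stationary Gaussian processes with a covariance $R$ such that
$$R\in C^\infty,\qquad R(0)>0,\qquad f:=-R'\ge0\ \text{ on }[0,\infty),\qquad R(x)=0\ \text{ for }|x|\ge1.\tag{2.1}$$
An example is white noise convolved with a smooth, even, unimodal bump supported in $[-\frac12,\frac12]$. Note that $R\ge0$ and $R''(0)<0$.

Constants $C,c>0$ depend only on $R$ and may change from line to line. This includes the constant in
$$\mathcal L(s)=\exp\{C[\log(2+s)]^{9/10}\}=s^{o(1)}.$$
The density of a random set is its mean number of points per unit length. We use freely the fact that moving points or mass by a translation-covariant rule preserves the mean amount per unit length.

Let $h_n$ be the potential at time $-n$, just before the kick, and write $h=h_0$, $u=h'$. One time step is
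$$h_{n-1}(x)=\min_y\left[h_n(y)+F_n(y)+\tfrac12(x-y)^2\right].\tag{2.2}$$
Hence $h_n(y)-y^2/2$ is concave, and the convex hull of
$$\Phi_n(y)=y^2/2+h_n(y)+F_n(y)$$
is $C^1$. The derivative of the hull is the Lagrangian map, which advances fluid particles by one step. It collapses every interval on which the hull is affine into a shock. Let $X_n$ be the composed map from time $-n$ to time $0$, and let $m_n(x)$ be the length of the interval $I_n(x)=X_n^{-1}(x)$.

A function cannot touch its convex hull at a concave corner. Each shock is therefore carried to a shock, of which it is a *parent*. The *age* of a shock at time $0$ is the largest $n$ for which it has an ancestor at time $-n$, or zero if it has none.

Suppose that the fluid is at rest until time $-N$, so that $h_N=0$. Then
$$h(x)=\min_{\gamma_0=x}\mathcal A(\gamma),\qquad \mathcal A(\gamma)=\sum_{n=1}^N\left[\tfrac12v_n^2+F_n(\gamma_n)\right],\qquad v_n=\gamma_{n-1}-\gamma_n.$$
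Minimizers satisfy Newton's equation
$$v_n-v_{n+1}=F_n'(\gamma_n),\qquad v_{N+1}=0.\tag{2.3}$$
The endpoints of $I_n(x)$ trace the leftmost and rightmost minimizers from $x$. We denote the rightmost one by $Y_n(x)$; it is strictly increasing in $x$. By stationarity, $h$ is almost surely differentiable at any fixed $x$. The minimizer is then unique and $v_1=u(x)$. For fixed $N$, these variables have finite moments of every order.

We shall often use the following *exchange rule*. If two paths with difference $r$ exchange their tails between depths $j$ and $j+1$, their total action changes by $r_jr_{j+1}$.

To reach the stationary regime, choose $N$ uniformly in $\{1,\dots,M\}$. A *steady state* is any limit point in law, as $M\to\infty$, of the process $(h_n-h_n(0),F_n)_n$. In a steady state we consider four quantities:

- $\rho(T)$ is the density of shocks of age at least $T$.
- $\hat\rho(T)$ is the density of shocks with $m_n\ge1$ for some $n\ge T$. This corresponds to the geometric definition of $T$-global shocks in [1].
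- $p(A)=[\rho(A)-\rho(A+1)]/\rho(0)$ is the probability that a typical shock has age $A$.
- $\tau(\ell)$ is the number of steps needed to gather all the fluid in $[0,\ell]$ into one shock.

**Theorem.** *Assume (2.1). Steady states exist. In each of them $0<\rho(0)<\infty$ and, for all integers $T,A\ge1$,*
$$\frac{T^{-2/3}}{\mathcal L(T)}\le\rho(T),\ \hat\rho(T)\le\mathcal L(T)\,T^{-2/3},\tag{2.4}$$
$$\frac{A^{-5/3}}{\mathcal L(A)}\le p(A)\le\mathcal L(A)\,A^{-5/3}.\tag{2.5}$$
*Moreover, $\log\tau(\ell)/\log\ell\to3/2$ in probability as $\ell\to\infty$.*

We work with finite $N$ until the limit is taken in Sec. VI. Depths beyond $N$ are omitted from sums and maxima.

## III. An exact relation for pairs of minimizers

For $x>0$, put $a_n=Y_n(0)$, $b_n=Y_n(x)$, $d_n=b_n-a_n$ and
$$H=h(x)-h(0),\qquad V_N(x)=\mathbb EH^2,\qquad K_n(x)=\mathbb Ef(d_n)\ge0.$$
The weight $f(d_n)$ vanishes when the minimizers are far apart and is small once they have converged. Thus $K_n$ measures encounters at the forcing scale.

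**Lemma 1.** *For $1\le S\le N$,*
$$V_N(x)=2\int_0^x\sum_nK_n(y)\,dy,\qquad S\sum_{n\ge S}K_n(x)\le-\mathbb E[Y_S(0)H].\tag{3.1}$$

*Proof.* We first show that
$$\mathbb E\big[F_n'(Y_n(x_1))\,h(x_2)\big]=\mathbb E\,R'\big(Y_n(x_1)-Y_n(x_2)\big).\tag{3.2}$$
Freeze all kicks except $F=F_n$. Then $h(x_i)=\min(U_i+F)$, where $U_i$ is continuous and grows quadratically. For $0<\vartheta\le1$, let $\mu_i$ be the probability measure with density proportional to $e^{-(U_i+F)/\vartheta}$, and put $\Psi=-\vartheta\log\int e^{-(U_2+F)/\vartheta}$. Gaussian integration by parts gives
$$\mathbb E\Big[\Psi\!\int F'd\mu_1\Big]=\mathbb E\iint R'(y-y')\,\mu_1(dy)\mu_2(dy')+\frac1\vartheta\,\mathbb E\Big[\Psi\!\iint\big(R'(y-y')-R'(0)\big)\mu_1(dy)\mu_1(dy')\Big].$$
The last term vanishes because $R'$ is odd. Both $|\Psi|$ and $\int|F'|d\mu_1$ are bounded, uniformly in $\vartheta$, by a polynomial in $\sup_y(|F|+|F'|)/(1+|y|)$, which has Gaussian tails. Letting $\vartheta\to0$ and using uniqueness of the minimizers gives (3.2).

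By (2.3), $v_n=\sum_{j\ge n}F_j'(\gamma_j)$. Hence, along either $a$ or $b$,
$$\mathbb E[v_nH]=\sum_{j\ge n}K_j(x).\tag{3.3}$$
Taking $n=1$ along $b$ gives $V_N'/2$. Summing over $n\le S$ along $a$ gives the inequality in (3.1). ∎

## IV. Close encounters of minimizers

Fix $N_0$ and, until the end of Sec. V, let $N\le N_0$. Put $\alpha=1/300$ and let $Q_0$ be a large constant. Define $Q$ as the smallest number at least $Q_0$ such that
$$V_N(x)\le Qx^{1+\alpha}\qquad(x\ge1,\ N\le N_0).$$
It is finite because each $V_N$ is bounded. No constant below depends on $N_0$ or $Q$, and we shall eventually show that $Q\le C$.

Two crude bounds are needed. Concavity of $h(y)-y^2/2$ gives
$$\|u(0)\|_2\le2\sqrt{V_N(1)}+\tfrac12.\tag{4.1}$$
For an integer $S\ge Q$, let $a^*=\max_{n\le2S}|a_n|$ and $F^*=\max_{n\le2S}\sup_y|F_n'(y)|/\sqrt{1+|y|}$. Equation (2.3) implies $a^*\le2S|u(0)|+4S^2F^*\sqrt{1+a^*}$. Since $\mathbb E(F^*)^4\le CS$,
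$$\|a^*\|_2\le CS^5.\tag{4.2}$$

**Proposition 2.** *Let $P_x=\mathbb P(\min_jd_j\le1)$. For $S\ge Q$ and $x>0$,*
$$\sum_{n\le S}K_n(x)\le\mathcal L(S)P_x+S^{-10}.\tag{4.3}$$

We modify the force so that an encounter becomes an event that can occur essentially only once. Perturbing the medium to make paths coalesce is familiar in first-passage percolation; see, e.g., [15]. Here a second perturbation is needed to prevent the paths from joining too early.

### A monotone quantity

Let $B_n^x(y)$ be the least action from $x$ at depth $0$ to $y$ at depth $n$, without the term $F_n(y)$. The continuous function $D_n=B_n^x-B_n^0$ depends only on $F_1,\dots,F_{n-1}$. It is nonincreasing, by the exchange rule applied to crossing paths. Optimality of $a$ and $b$ gives
$$D_n(b_n)\le H\le D_n(a_n).\tag{4.4}$$
Put $\Delta_n=D_n(a_n)-D_n(b_n)$. Prolonging paths along $a$ shows that $D_n(a_n)$ is nonincreasing in $n$. Likewise, $D_n(b_n)$ is nondecreasing. Together with an exchange of the tails of $a$ and $b$, this yields
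$$0\le\Delta_{n+1}\le\min(\Delta_n,\ d_nd_{n+1}).\tag{4.5}$$

### Two modifications of the force

Choose large constants $C_0$, then $C_1$, then $Q_0$, and set
$$\lambda=C_0\sqrt{\log S},\quad\delta=\lambda^{-1/4},\quad\beta=C_1\lambda^{3/4},\quad k=4\lceil\lambda^4\rceil,\quad\epsilon=\lambda^{4/5}/k,\quad\eta=S^{-40}.$$
Let $\mathcal G$ be the event that $a^*\le S^{20}$ and that $|F_j^{(i)}|<\lambda$ on $[-S^{21},S^{21}]$ for $0\le i\le3$, $j\le2S$. By (4.2) and Gaussian tails, $\mathbb P(\mathcal G^c)\le CS^{-30}$.

We have $f(d)\le Cd\,\mathbf1_{d\le1}$. In (4.3), the event $\mathcal G^c$ therefore contributes at most $CS^{-29}$, and the depths $n>N-k$ at most $CkP_x$. It remains to sum $\mathbb E[d_n\mathbf1_E]$ over the events
$$E=E_{n,z}=\mathcal G\cap\{z\le a_n<z+\delta,\ d_n\le1\},$$
where $n\le\min(S,N-k)$, $z\in\delta\mathbb Z$ and $|z|\le2S^{20}$. Fix such a pair, and put $j_0=n+k/2$.

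*Wells.* Let $\zeta=(\zeta_n,\dots,\zeta_N)$ be the minimizer for $h_n(z)$. It depends only on kicks deeper than $n$. Define
$$\tilde F_j=F_j-\epsilon R(\cdot-\zeta_j),\qquad n<j\le n+k,$$
leaving the other kicks unchanged. Let $\mathcal G'$ be the event that $|F_j(\zeta_j)|<\lambda$ for these $j$. For every measurable $\Psi\ge0$,
$$\mathbb E[\mathbf1_{\mathcal G'}\Psi(\tilde F)]\le e^{2\lambda^{9/5}}\,\mathbb E\Psi(F).\tag{4.6}$$

To prove this, first restrict the paths defining $\zeta$ to a grid, breaking ties in a fixed order. Digging wells along a path $\sigma$ lowers its action at least as much as that of any other path. This deterministic shift therefore maps $\{\zeta=\sigma\}$ into itself. Its Cameron–Martin factor is
$$\exp\Big[\epsilon\sum_jF_j(\sigma_j)-\epsilon^2kR(0)/2\Big],$$
which is at least $e^{-2\lambda^{9/5}}$ on $\mathcal G'$. Summing over the disjoint events $\{\zeta=\sigma\}$ proves (4.6) on the grid. As the mesh tends to zero, the grid minimizer converges to $\zeta$. Fatou's lemma gives (4.6) for bounded continuous $\Psi$, and hence in general.

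*A local push.* Let $g_0$ be the convolution of $y\mathbf1_{|y|\le4}$ with $R/\int R$, and put $g=g_0(\cdot-z)$. Then $|g|\le4$ and $g(y)=y-z$ on $[z-3,z+3]$. Also $g\le0$ to the left of $z$ and $g\ge0$ to the right. Gaussian regression gives
$$F_n=F_n^\perp+\xi g,$$
where $\xi$ is a fixed multiple of $\int_{-4}^4yF_n(z+y)\,dy$ and is independent of $F_n^\perp$. On $\mathcal G$ we have $|\xi|\le C\lambda$.

Now freeze all randomness except $\xi$, and regard $E$ as a set of values of $\xi$. Neither $\zeta$ nor $D_n$ depends on $\xi$. A tilde marks quantities computed after digging the wells.

**Lemma 3.** *Let $\xi_0\in E$ and $H_0=H(\xi_0)$. Then $\mathcal G'$ holds, the second differences of $\zeta$ between depths $n$ and $n+k$ are bounded by $\lambda$, and:*

*(a) $\tilde H(\xi_0-\beta)\le H_0\le\tilde H(\xi_0+\beta)$.*

*(b) If $|\xi-\xi_0|\le\beta+1$, both $\tilde a$ and $\tilde b$ are within $\eta^2$ of $\zeta$ at depths $j_0$ and $j_0+1$.*

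*Proof.* For a path $\sigma$ from $0$ or $x$, let $\mathcal E(\sigma)=\mathcal A(\sigma)-h(\sigma_0)\ge0$ be its excess action at $\xi_0$, without wells. Put $\bar R=R(0)-R$, so that $\bar R(r)\ge c\min(r^2,1)$. At $\xi=\xi_0+t$, the modified minimizers minimize
$$\mathcal E_t(\sigma)=\mathcal E(\sigma)+tg(\sigma_n)+\epsilon\sum_{j=n+1}^{n+k}\bar R(\sigma_j-\zeta_j),$$
and
$$\tilde H-H_0=\min_{\sigma_0=x}\mathcal E_t-\min_{\sigma_0=0}\mathcal E_t.\tag{4.7}$$

*Test paths.* For $\gamma\in\{a,b\}$, let $\gamma[y]$ be $\gamma$ with $\gamma_n$ moved to $y$. Let $\gamma[y]\zeta$ be the same path continued along $\zeta$ after depth $n$. Taylor's formula and (2.3) give $\mathcal E(\gamma[y])\le C\sqrt\lambda$ when $|y-\gamma_n|\le2\delta$. The difference $\mathcal E(\gamma[y]\zeta)-\mathcal E(\gamma[y])$ is affine in $y$, has slope $\gamma_{n+1}-\zeta_{n+1}$, and is nonpositive at $y=z$.

Any path with $\mathcal E(\sigma)\le\lambda$ and $|\sigma_n-z|\le2$ satisfies
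$$|\sigma_{n-1}-2\sigma_n+\sigma_{n+1}|\le4\sqrt\lambda.$$
Otherwise, moving $\sigma_n$ by $\pm\sqrt\lambda$ would make its excess negative. Applying this to $a$, $b$ and $a[z]\zeta$, and using $d_{n-1}\ge0$, we get $|a_{n+1}-\zeta_{n+1}|+d_{n+1}\le C\sqrt\lambda$. Consequently
$$\sigma^-=a[z-\delta]\zeta,\quad\sigma^+=b[b_n+\delta]\zeta\qquad\text{satisfy}\qquad\mathcal E(\sigma^\pm)\le C\sqrt\lambda\le\beta\delta.\tag{4.8}$$
Also $|\zeta_{n+1}-\zeta_n|\le3S^{20}$. By induction in (2.3), $|\zeta_j|\le S^{21}/2$ up to depth $n+k$. This proves the first two assertions.

*Proof of (a).* Take $t=-\beta$. If $\tilde a_n>b_n$, then (4.4) gives $\tilde H\le D_n(\tilde a_n)\le D_n(b_n)\le H_0$. Otherwise $g(\tilde a_n)\le g(\sigma_n^+)-\delta$. Then $\mathcal E_t(\tilde a)\ge\mathcal E_t(\sigma^+)$ by (4.8), and (4.7) again gives $\tilde H\le H_0$.

Take $t=\beta$. If $\tilde b_n<z$, then $\tilde H\ge D_n(\tilde b_n)\ge D_n(a_n)\ge H_0$. Otherwise $\mathcal E_t(\tilde b)\ge0\ge\mathcal E_t(\sigma^-)$, and again $\tilde H\ge H_0$.

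*Proof of (b).* Let $\sigma$ be $\tilde a$ or $\tilde b$, and put
$$r_j=\sigma_j-\zeta_j,\qquad\Sigma(l)=\sum_{|j-j_0|\le l}\min(r_j^2,1).$$
Comparison with the test path from the same starting point gives $\epsilon\sum_j\bar R(r_j)\le C\lambda^{3/4}$. Thus $|r_j|>1$ at no more than $Ck\lambda^{-1/20}$ of the $k$ depths.

Exchange the pieces of $\sigma$ and $\zeta$ with $|j-j_0|\le l$, where $1\le l\le k/2-2$. Since $\zeta$ is optimal without wells and $\sigma$ is optimal with them, the exchange rule gives
$$c\epsilon\,\Sigma(l)\le r_{j_0-l-1}r_{j_0-l}+r_{j_0+l}r_{j_0+l+1}.$$
For all but $Ck\lambda^{-1/20}$ values of $l$, the right side is at most $\Sigma(l+1)-\Sigma(l-1)$. For those values, $\Sigma(l+1)\ge(1+c\epsilon)\Sigma(l-1)$. Hence
$$\Sigma(k/4)\le k(1+c\epsilon)^{-k/10}\le e^{-c\lambda^{4/5}}.\tag{4.9}$$

A cutoff argument of Agmon type now improves the decay rate from $\epsilon$ to $\sqrt\epsilon$. Both paths solve the modified Newton equation, because $R'(0)=0$. By (4.9) and the bound on $F_j'''$, for $|j-j_0|\le k/4$,
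$$r_{j+1}-2r_j+r_{j-1}=W_jr_j,\qquad W_j\ge F_j''(\zeta_j)+c\epsilon.$$
For a cutoff $\chi$ supported in this range and $\phi=\chi r$, summation by parts gives
$$\sum_j\left[(\phi_{j+1}-\phi_j)^2+W_j\phi_j^2\right]=\sum_j(\chi_{j+1}-\chi_j)^2r_jr_{j+1}.$$
The second variation of the original action at $\zeta$ is nonnegative, so the left side is at least $c\epsilon\sum\phi_j^2$. Let $\chi=1$ for $|j-j_0|\le l$, decreasing linearly to zero over $w=\lceil C/\sqrt\epsilon\rceil$ further steps. We obtain $\Sigma(l)\le\frac12\Sigma(l+w)$ whenever $l+w\le k/4$. Therefore
$$\Sigma(1)\le e^{-ck\sqrt\epsilon}\le e^{-c\lambda^{12/5}}\le\eta^4.\qquad∎$$

### Counting the encounters

We now finish the proof of Proposition 2. Let $J$ be an integer unit interval meeting $E$, let $J^+$ be its $\beta$-neighborhood, and put $\mathcal C=H(E\cap J)$.

On $E$, the function $H$ is unchanged if paths are required to lie in $[z,z+2]$ at depth $n$. There $g$ is linear and $D_n$ is nonincreasing. The restricted function is therefore Lipschitz and nondecreasing in $\xi$, with derivative $d_n$ almost everywhere on $E$. Thus
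$$\int_{E\cap J}d_n\,d\xi=|\mathcal C|.\tag{4.10}$$

By Lemma 3(a) and continuity, $\mathcal C\subset\tilde H(J^+)$. The function $\tilde H$ is Lipschitz, with derivative $g(\tilde b_n)-g(\tilde a_n)$ almost everywhere. Cover $J^+$ by
$$J_1=\{\tilde d_n<\eta\},\qquad J_2=\{\tilde d_n\ge\eta,\ \tilde\Delta_n<\eta^2\},\qquad J_3=\{\tilde\Delta_n\ge\eta^2\}.$$
Then $|\tilde H(J_1)|\le C\beta\eta$ and $|\tilde H(J_3)|\le8|J_3|$.

Suppose $H_0\in\mathcal C\cap\tilde H(J_2)$. By (4.4), the interval $\{y:|D_n(y)-H_0|\le\eta^2\}$ has length at least $\eta$ and meets $[z,z+2]$. It therefore contains a point of $\eta\mathbb Z\cap[z-1,z+3]$. This confines $H_0$ to a set of measure at most $10\eta$. Altogether,
$$|\mathcal C|\le8|J_3|+C\beta\eta.\tag{4.11}$$

By Lemma 3 and (4.5), for $\xi\in J_3$ the modified force belongs to the event
$$E'_{n,z}=\left\{\Delta_n\ge\eta^2>\Delta_{n+k},\quad d_{j_0}\le1,\quad\big|z-a_{j_0}-\tfrac k2(a_{j_0}-a_{j_0+1})\big|\le k^2\lambda\right\}.$$
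The Gaussian density of $\xi$ varies on $J^+$ by a factor at most $e^{C\lambda\beta}$, and the intervals $J^+$ overlap at most $C\beta$ times. Sum (4.10) and (4.11) over $J$ with these weights, average over the frozen variables, and use (4.6). This gives
$$\mathbb E[d_n\mathbf1_E]\le e^{C\lambda^{9/5}}\,\mathbb P(E'_{n,z})+C\beta\eta.$$

Since $\Delta_n$ is monotone, a given realization belongs to $E'_{n,z}$ for at most $k$ values of $n$. Each allows at most $Ck^2\lambda/\delta$ values of $z$. Hence $\sum_{n,z}\mathbb P(E'_{n,z})\le\lambda^CP_x$. The error terms sum to less than $S^{-11}$, which proves (4.3). ∎

## V. Displacement of fluid particles

**Proposition 4.** *One has $Q\le C$. For all $N\ge S\ge C$ and $x>0$,*
$$\mathbb E|X_S(0)|\le\mathcal L(S)S^{2/3},\qquad\sum_{n\ge S}K_n(x)\le x\,\mathcal L(S)S^{-2/3}.\tag{5.1}$$

We compare solutions with different mean slopes, in the spirit of the coupling method of [14]. Galilean invariance and Proposition 2 replace the explicit invariant measures used there. In the first four steps, $Q\le S\le N_0$.

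*Step 1: the solution with exactly $S$ kicks.* Take $N=S$, let $\gamma$ be the minimizer from $0$, and put $s^2=\operatorname{Var}h(0)$. For $0\le i<j\le S$, define
$$\Gamma(\theta)=\min_{\sigma_0=0}\left[\mathcal A(\sigma)+\theta(\sigma_j-\sigma_i)\right].$$
Completing the square and translating the kicks shows that $\Gamma(\theta)$ has the law of $h(0)-\theta^2(j-i)/2$. For $\theta>0$,
$$\theta|\gamma_j-\gamma_i|\le\Theta:=\Gamma(0)-\min_\pm\Gamma(\pm\theta),\qquad\|\Theta\|_2\le\tfrac12\theta^2(j-i)+3s.\tag{5.2}$$
Optimizing in $\theta$ gives $\|\gamma_j-\gamma_i\|_2\le4\sqrt{s(j-i)}$.

Bound $\gamma^*=\max_j|\gamma_j|$ by the sum, over dyadic scales, of the largest increment at each scale. Bounding each squared maximum by the sum of squares yields $\|\gamma^*\|_2\le C\sqrt{sS}\log S$.

Spatial translations of the kicks are mixing, so $V_S(x)\to2s^2$ as $x\to\infty$. By (3.1), (4.3) and the trivial bound $\sum_nK_n\le CSP_x$,
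$$s^2\le\int_0^\infty\left[\mathcal L(S)P_x+\min(S^{-10},CSP_x)\right]dx.$$
Now $P_x\le2\,\mathbb P(2\gamma^*+1\ge x)$. Using Chebyshev's inequality in the second term, we get $s^2\le\mathcal L(S)(1+\|\gamma^*\|_2)$. Therefore
$$s\le\mathcal L(S)S^{1/3}.\tag{5.3}$$

*Step 2: increments of the potential.* From now on $\theta=S^{-1/3}$. Set
$$\kappa=1+\sup\{V_N(x)/x:\ N\le N_0,\ 1\le x\le2S^{30}\}\le CQS^{1/10}.$$
For any $N\le N_0$, let $M_j=\sup_{|y|\le2^j}|h(y)-h(0)|$, and choose $j_1$ with $S^{30}\le2^{j_1}<2S^{30}$. The same dyadic argument, with (4.1) on unit intervals, gives
$$\mathbb EM_j^2\le C(j+1)^2\kappa2^j\quad(j\le j_1),\qquad\mathbb EM_j^2\le Cj^2Q2^{(1+\alpha)j}\quad(j>j_1).$$
Put
$$\Xi=M_0+\sum_{j=1}^{j_1}(M_j-\theta2^{j-2})_+,\qquad Z=\sum_{j>j_1}2^{1-j}M_j.$$
Using $(M-t)_+\le M^2/4t$, we obtain, for all $y$,
$$|h(y)-h(0)|\le\Xi+(\theta/2+Z)|y|,\qquad\mathbb E\Xi\le C\kappa(\log S)^3S^{1/3},\qquad\|Z\|_2\le CS^{-9}.\tag{5.4}$$

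*Step 3: arbitrary $N\ge S$.* Let $L(y)$ be the least action of the first $S$ steps from $0$ to $y$. Then $Y=Y_S(0)$ minimizes $L+h_S$, whereas $\gamma_S$ from Step 1 minimizes $L$. Take $i=0$ and $j=S$ in (5.2). The definition of $\Theta$ gives
$$\theta|Y|\le\Theta+L(Y)-L(\gamma_S)\le\Theta+h_S(\gamma_S)-h_S(Y).$$
Apply (5.4) to $h_S$, which is a solution with $N-S$ kicks, and use $\theta|\gamma_S|\le\Theta$. This gives
$$\theta|Y|\le3\Theta+4\Xi+2Z(|Y|+|\gamma_S|).$$
By (4.2) and (5.2)–(5.4),
$$\mathbb E|Y|\le\kappa\mathcal L(S)S^{2/3}.\tag{5.5}$$

*Step 4: encounters at large depth.* Put $X=X_S(0)$. By translation invariance, for almost every $y$ the pair $(\mathbf1_{Y>y},u(x'))$ has the same law as $(\mathbf1_{X<-y},u(x'-y))$. Thus $X$ has the law of $-Y$. Integrating over $y$ also gives
$$\mathbb E[Yu(x')]=\mathbb E\int_0^{-X}u(x'-y)\,dy=\mathbb E[h(x')-h(x'+X)].$$
By (5.4), centered at $x'$, and by (5.5) and (4.2), the right side is at most $\kappa\mathcal L(S)S^{1/3}$ in absolute value. Integrate over $0\le x'\le x$ and use (3.1):
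$$\sum_{n\ge S}K_n(x)\le x\,\kappa\mathcal L(S)S^{-2/3}\le CxQS^{-1/2}.\tag{5.6}$$
This is trivially true also for $S>N$.

*Step 5: removing $Q$.* Choose $S=\lceil(1+x)^2Q^2\rceil$ in (4.3) and (5.6). Then $\sum_nK_n(x)\le\mathcal L((1+x)Q)$. By (3.1), for $x\ge1$,
$$V_N(x)\le x\mathcal L(xQ)\le CQ^\alpha x^{1+\alpha}.$$
The definition of $Q$ forces $Q\le\max(Q_0,CQ^\alpha)$. Hence $Q\le C$, uniformly in $N_0$. It follows that $V_N(x)\le x\mathcal L(x)$ for $x\ge1$, so $\kappa\le\mathcal L(S)$. Equations (5.5) and (5.6) now give (5.1). ∎

## VI. Density of $T$-global shocks and PDF of their age

### Mergers and the total density

The two mechanisms in this subsection, merging by a concave kick and control of oscillations, also appear in [6] for shot noise. We give a direct proof for Gaussian kicks.

For every $\ell>0$,
$$p_\ell:=\mathbb P(F_n''<-2\text{ on }[0,\ell])>0.$$
Indeed, the Cameron–Martin space contains the convolution of $R$ with a truncated parabola, which can have any prescribed constant second derivative on $[0,\ell]$. On this event $\Phi_n$ is strictly concave on the interval, so the interval collapses into one shock.

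The kick is independent of the past. Consider a set of particles determined by the past, with an $\ell$-periodic law and density $r$. Cutting the line into cells of length $\ell$ shows that its image after one step has density at most
$$(1-p_\ell)r+p_\ell/\ell.\tag{6.1}$$

**Lemma 5.** *The density of shocks is bounded uniformly in $N$.*

*Proof.* Write $q_n=h_n''\le1$. We construct locally finite sets $\mathcal S_n$ outside which $h_n$ is smooth, starting from $\mathcal S_N=\varnothing$. Let $\mathcal Z_n$ be the set of zeros of $\Phi_n''=1+q_n+F_n''$ outside $\mathcal S_n$. Let $\mathcal S_{n-1}$ be the Lagrangian image of $\mathcal S_n\cup\mathcal Z_n$.

If $x\notin\mathcal S_{n-1}$, Rolle's theorem shows that its preimage is a single point $y$, with $\Phi_n''(y)>0$. The implicit function theorem then shows that $h_{n-1}$ is smooth near $x$, and
$$q_{n-1}(x)=G\big(q_n(y)+F_n''(y)\big),\qquad G(t)=\frac t{1+t},\quad t>-1.$$

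For integrable $\phi\ge0$ on $(-\infty,1]$, put $\mathcal V_n(\phi)=\mathbb E[\phi(q_n(0))|q_n'(0)|]$. Let $\varphi$ be the density of $F_n''(0)$, which is independent of $F_n'''(0)$. Changing variables from $x$ to $y$ gives
$$\mathcal V_{n-1}(\phi)\le\mathcal V_n(\Pi\phi)+C\|\Pi\phi\|_\infty,\qquad\Pi\phi(q)=\int_{-1}^\infty\phi(G(t))G'(t)\varphi(t-q)\,dt.$$
Here $\|\Pi\phi\|_\infty\le C\|\phi\|_1$. Integration over $q\le1$ gives $\|\Pi\phi\|_1\le\mathbb P(F_n''(0)>-2)\|\phi\|_1$, a strict contraction. Since $\mathcal V_N=0$, we conclude that $\mathcal V_n(\phi)\le C\|\phi\|_1$.

Rice's formula [16, Ch. 3] says that a $C^1$ Gaussian process $W$ with nondegenerate one-point laws has zeros with intensity $p_{W(y)}(0)\,\mathbb E(|W'(y)|\mid W(y)=0)$. Apply it to $\Phi_n''$, conditionally on $h_n$, between the points of $\mathcal S_n$. The density of $\mathcal Z_n$ is at most $C+\mathcal V_n(\varphi(1+\cdot))\le C$.

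By (6.1), the densities $r_n$ of $\mathcal S_n$ satisfy $r_{n-1}\le(1-p_1)r_n+C$. This closes the induction and bounds them uniformly. ∎

### The upper bound

Let $\rho_N(T)$ be the density of shocks of age at least $T$ for the solution with $N$ kicks. Put
$$\nu_n=\mathbb E\sum_{x\in[0,1)}f(m_n(x)).$$
The numbers $m_n(x)$ are the jumps of $Y_n$. Dividing the unit interval into $M$ equal parts, Fatou's lemma gives $\nu_n\le\liminf_{M\to\infty}MK_n(1/M)$. By (5.1),
$$\sum_{n\ge S}\nu_n\le\mathcal L(S)S^{-2/3}.\tag{6.2}$$

Choose $d_*\in(0,1]$ such that $f(d)\ge cd$ on $[0,d_*]$. For large $T$, every shock of age at least $2T$ falls into one of three classes.

*(i) $m_n<1$ for all $T<n\le2T$.* Follow an ancestor forward from time $-2T$. At each step it absorbs an adjacent unit interval with conditional probability at least $p_1$. By Lemma 5, this class has density at most $C(1-p_1)^T$.

*(ii) $m_N\ge d_*$.* The shock belongs to $X_N(d_*\mathbb Z)$. Iterate (6.1) with $\ell$ an arbitrarily large multiple of $d_*$. The density of this class tends to zero as $N\to\infty$.

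*(iii) $m_{n-1}\ge d_*>m_n$ for some $T<n\le N$.* Newton's equation for the two extreme minimizers gives
$$d_*\le m_{n-1}\le\Big(2+\sup_{I_n(x)}|F_n''|\Big)m_n.$$
If the supremum is at most $\log n$, then $f(m_n)\ge c/\log n$. These shocks have density at most $C\nu_n\log n$.

Otherwise, suppose that $I_n(x)$ starts in $[i,i+1)$. Then $\Lambda=\sup_{[i,i+2]}|F_n''|$ exceeds $\log n$. The intervals in question are disjoint and have length at least $d_*/(2+\Lambda)$, so at most $C(2+\Lambda)$ of them start in that cell. By Gaussian tails, their density is at most $Ce^{-c(\log n)^2}$.

Summing over $n>T$ in dyadic blocks and using (6.2), we obtain
$$\limsup_{N\to\infty}\rho_N(T)\le\mathcal L(T)T^{-2/3}.\tag{6.3}$$
Small values of $T$ are covered by Lemma 5.

### Passage to the steady state

Equip the continuous functions of sublinear growth with the norm $\sup_y|h(y)|/(1+|y|)$. For the kicks, also require local $C^3$ convergence. Since $Q\le C$, the bound (4.1) and the bound on $Z$ in (5.4), with $S$ arbitrarily large, make the laws of $h-h(0)$ tight. The step (2.2) is continuous in this norm. Thus steady states exist and solve (2.2). They are stationary in space and time, and each kick is independent of the past.

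Take an almost surely convergent representation of the approximating sequence. The convex hulls, and hence the Lagrangian maps, converge locally uniformly. Fatou's lemma extends the bound on $\mathbb E|X_S(0)|$ to the steady state.

Almost surely no $\Phi_n$ is affine on an interval, because the second differences of the kick have a density. A limiting shock of age at least $T$ is therefore $X_{T+1}(y)$ for some $y$ at which $\Phi_{T+1}$ lies strictly above its hull. This strict inequality persists in the approximations. So the shock is a limit of shocks of age at least $T$. Another application of Fatou's lemma gives
$$\rho(T)\le\limsup_{N\to\infty}\rho_N(T).$$
This proves the upper bound on $\rho$ in (2.4) and the bound $\rho(0)\le C$. From here on we work in the steady state.

A particle enters a shock within $\lceil n/2\rceil$ steps, except with probability at most $(1-p_1)^{n/2}$. Hence the points of $X_n(\mathbb Z)$ that are not shocks of age at least $\lfloor n/2\rfloor$ have density at most
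$$(1-p_1)^{n/2}.\tag{6.4}$$
Every shock with $m_n\ge1$ belongs to $X_n(\mathbb Z)$. Summing (6.4) over $n\ge T$ gives $\hat\rho(T)\le\rho(\lfloor T/2\rfloor)+Ce^{-cT}$.

### The lower bound

Let $T$ be large, and choose $w=\mathcal L(T)T^{2/3}\ge\mathbb E|X_{T+1}(0)|$. The kicks have finite range. So, with probability at least $0.9$, we have $F_{T+1}''<-2$ on some unit subinterval of $[0,w]$. By Markov's inequality, with probability at least $0.8$,
$$X_{T+1}(0)\ge-10w,\qquad X_{T+1}(w)\le11w.$$
When both events occur, $[-10w,11w]$ contains a shock of age at least $T$ with $m_{T+1}\ge1$. Therefore
$$\rho(T),\ \hat\rho(T)\ge\frac1{30w}.$$
Both densities are nonincreasing in $T$, so this completes (2.4) and gives $\rho(0)\ge c$.

### The PDF of the age

A shock of age exactly $A+1$ has a parent of age exactly $A$, and distinct shocks have distinct parents. Time stationarity therefore gives $p(A+1)\le p(A)$. Consequently, for any integer $A'>A$,
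$$\frac{\rho(A)-\rho(A')}{A'\rho(0)}\le p(A)\le\frac{2\rho(\lfloor A/2\rfloor)}{A\rho(0)}.$$
Take $A'=\lceil A\exp\{C'[\log(2+A)]^{9/10}\}\rceil$. For $C'$ large enough, (2.4) gives $\rho(A')\le\rho(A)/2$. This proves (2.5).

### The absorption time

By time stationarity, $\mathbb P(\tau(\ell)>T)=\mathbb P(X_T(0)\ne X_T(\ell))$. For $\ell=1$, this probability equals the density of $X_T(\mathbb Z)$. A union bound, (6.4) and (2.4) give
$$\mathbb P(\tau(\ell)>T)\le\lceil\ell\rceil\,\mathcal L(T)T^{-2/3}.$$
If the two end particles have merged, their absolute displacements sum to at least $\ell$. By (5.1),
$$\mathbb P(\tau(\ell)\le T)\le\mathcal L(T)T^{2/3}/\ell.$$
Taking $T=\lfloor\ell^{3/2\pm\varepsilon}\rfloor$ completes the proof of the theorem. ∎

## VII. Concluding remarks

We have proved the three exponents proposed in [1]: $2/3$ for the density of $T$-global shocks, $5/3$ for their age, and $3/2$ for the absorption time. The definitions of a $T$-global shock by age and by separation of minimizers give the same exponent. A Galilean transformation extends the results to any mean velocity.

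The mechanism for the upper bound is that an old shock leaves a trace in velocity correlations. Its two extreme minimizers must pass through the forcing scale at a large depth, and there they contribute a positive amount to (3.3). The total of these contributions is controlled by the increment of the potential over the distance travelled by a fluid particle.

Several questions remain. The factor $\mathcal L$ comes mainly from the Gaussian shifts in Sec. IV, and we have not shown that it can be replaced by a constant. Monotonicity of $R$ is needed for the sign of $K_n$, so oscillating covariances, including the band-limited one simulated in [1], are not covered. We have not treated forcing that acts continuously in time. Finally, the ordering of minimizers is used throughout, and the argument does not extend as it stands to higher dimensions.

## References

1. J. Bec and K. Khanin, *Forced Burgers equation in an unbounded domain*, J. Stat. Phys. **113**, 741 (2003).
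2. W. E, K. Khanin, A. Mazel and Ya. Sinai, *Invariant measures for Burgers equation with stochastic forcing*, Ann. Math. **151**, 877 (2000).
3. Y. Bakhtin, E. Cator and K. Khanin, *Space-time stationary solutions for the Burgers equation*, J. Amer. Math. Soc. **27**, 193 (2014).
4. Y. Bakhtin, *Inviscid Burgers equation with random kick forcing in noncompact setting*, Electron. J. Probab. **21**, no. 37 (2016).
5. Y. Bakhtin and K. Khanin, *On global solutions of the random Hamilton–Jacobi equations and the KPZ problem*, Nonlinearity **31**, R93 (2018).
6. Y. Bakhtin, *Hyperbolicity of one-sided minimizers for the noncompact Burgers equation with random kick forcing*, arXiv:2612.31322.
7. R. Basu, S. Sarkar and A. Sly, *Coalescence of geodesics in exactly solvable models of last passage percolation*, arXiv:1704.05219.
8. M. Balázs, R. Basu and S. Bhattacharjee, *Geodesic trees in last passage percolation and some related problems*, arXiv:2308.07312.
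9. Y. Gu, J. Quastel and T. Xian, *Height function covariance and point-to-line coalescence in the directed landscape*, arXiv:2611.33444.
10. R. Zhang, *Coalescence and the two-point covariance in the directed landscape*, arXiv:2611.30085.
11. A. Bou-Rabee, Z. Yang and L. Zhang, *Strong KPZ universality for the last-passage percolation*, preliminary preprint (2026), as reported by B. Kołodziejek, E. Sorensen and X. Zeng, arXiv:2612.24334.
12. Y. Gu and J. Quastel, *Integration by parts and invariant measure for KPZ*, preprint (2024).
13. F. Rassoul-Agha, X. Shen, R. Zhang and G. Zheng, *Coalescence and fluctuations of O'Connell–Yor polymers via the free-energy correlation profile*, arXiv:2609.02064.
14. M. Balázs, E. Cator and T. Seppäläinen, *Cube root fluctuations for the corner growth model associated to the exclusion process*, Electron. J. Probab. **11**, 1094 (2006).
15. B. Dembin, D. Elboim and R. Peled, *Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation*, Geom. Funct. Anal. **34** (2024).
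16. J.-M. Azaïs and M. Wschebor, *Level Sets and Extrema of Random Processes and Fields* (Wiley, 2009).
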